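\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rd}{\R^d}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\nm}[2]{\|{#1}\|_{#2}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{deft}{Definition}

\begin{document}

\title{Quasilinear Schr\"odinger flows for non-decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55; Secondary 35A01, 35B15, 58J90}
\keywords{Schr\"odinger map, quasilinear Schr\"odinger equation, non-decaying data,
H\"older space, almost periodic function, Euler--Korteweg system}

\begin{abstract}
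We study quasilinear dispersive equations on $\rd$ for bounded initial data, with no assumption of
decay or periodicity. The Schr\"odinger map equation into a compact K\"ahler manifold is locally
solvable, in a natural uniqueness class, for all data in the H\"older space $C^s$ if and only if
$s>d+1$. Quasilinear Hamiltonian Schr\"odinger systems, among them the irrotational Euler--Korteweg
system, are locally solvable for $s>d+3$. Both existence results come from a general theorem. It
turns periodic energy estimates for an equation of order $m$ into existence for non-decaying data,
with the same loss of $md/2$ derivatives as for the linear equation.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

A Schr\"odinger map is a function $u:[0,T]\times\rd\to M$, with values in a K\"ahler manifold
$(M,J)$, that satisfies
\begin{equation}\label{sm}
\partial_tu=J(u)\,\tau(u),\qquad u(0)=u_0 .
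\end{equation}
We take $M$ to be compact, of positive dimension, and isometrically embedded in $\R^N$. The tension
field $\tau(u)$ is then the tangential part of $\Delta u$. For the sphere $S^2$ the equation reads
$\partial_tu=u\times\Delta u$, which is the Landau--Lifshitz model of a ferromagnet.

Local existence for \eqref{sm} was proved by Sulem, Sulem and Bardos \cite{SSB} for the sphere, and
by Ding and Wang \cite{DW} and McGahagan \cite{McG} for general targets. In these theorems either
$\nabla u_0$ is square integrable or the domain is compact. The situation is similar for other
quasilinear Schr\"odinger equations, where the data are localized \cite{KPV,MMT}, periodic
\cite{FI}, or localized perturbations of a given solution \cite{BDD}.

Many natural configurations are of none of these kinds. A superposition of infinitely many spin
waves, or a disordered texture that fills all of space, is merely bounded together with some of its
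derivatives. In this paper we solve the local Cauchy problem for such data.

There are two obstacles. The first is the infinite speed of propagation. For symmetric hyperbolic
systems, Kato \cite{Ka} removed all conditions at infinity by means of the uniformly local Sobolev
spaces $H^k_{\ul}$, whose norm is the supremum of the $H^k$-norms over unit cubes. Alazard, Burq and
Zuily \cite{ABZ} did the same for gravity water waves. In both cases short waves travel with bounded
speed. For the Schr\"odinger equation, waves of frequency $\lambda$ that are spread over a ball of
radius $\lambda$ can meet at one point in unit time. As a result $e^{it\Delta}$ does not act on
$H^k_{\ul}$, and it loses exactly $d$ derivatives on the H\"older spaces $C^s$ of bounded functions
\cite{Mi}; see also \cite{BSa}.

The second obstacle is the presence of derivatives in the nonlinearity. Without them one may iterate
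in an algebra that contains non-decaying functions and is preserved by the linear flow, such as the
modulation space $M^{\infty,1}$ \cite{BO}. For the cubic equation on the line this has recently led
to global theorems, due to Klaus \cite{Kl} and to Kotani, Wang, Xu and Zhang \cite{KWXZ}. Through
the Hasimoto transform the local semilinear theory also reaches \eqref{sm} when $d=1$ and $M=S^2$.
In general, however, \eqref{sm} has to be treated by energy estimates, and these are infinite for
our data. Approximation by data of period $L$ does not help directly, since the Sobolev norms grow
like $L^{d/2}$ and the resulting time of existence tends to zero. For $d\ge2$ we know of no
existence theorem that covers all data with bounded derivatives of every order.

Our main result provides such a theorem and determines exactly how much H\"older regularity is
needed. We call a weak solution of \eqref{sm} \emph{admissible} if $u$ and $\nabla u$ are continuous
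and bounded and $u(t)$ is bounded in $H^{\lfloor d/2\rfloor+1}_{\ul}$.

\begin{thm}\label{main}
Let $d\ge1$.

(a) If $s>d+1$, then every map $u_0\in C^s(\rd,M)$ gives rise to a unique admissible solution of
\eqref{sm} on an interval $[0,T]$. The time $T>0$ depends only on $d$, $s$, $M$ and a bound for
$\nm{u_0}{C^s}$. If $s\notin\Z$, then $u(t)$ is bounded in $C^{s-d}$.

(b) There are maps $u_0\in C^{d+1}(\rd,M)$, arbitrarily close to a constant in this norm, for which
\eqref{sm} has no admissible solution on any interval $[0,T]$.
\end{thm}

The proof also measures the influence of distant parts of the data.

\begin{cor}\label{local}
Let $s>d+1$, and let $u,v$ be the solutions of Theorem~\ref{main}(a) for data with $C^s$-norm at
most $R$.

(a) If $L\ge1$ and $|u_0-v_0|\le L^{-s}$ on the cube of side $L$ centered at $y$, then
$$|u(t,y)-v(t,y)|+|\nabla u(t,y)-\nabla v(t,y)|\le C_R\,L^{d+1-s},\qquad 0\le t\le T.$$

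(b) If $u_0$ is almost periodic in the sense of Bohr, then so is $u(t)$.

(c) If all derivatives of $u_0$ are bounded, then all derivatives of $u$ are bounded on
$[0,T]\times\rd$.
\end{cor}

The method uses very little of the structure of \eqref{sm}. We formulate it as an abstract theorem
for equations of any order (Theorem~\ref{abstract}), and apply it also to all quasilinear
Hamiltonian Schr\"odinger systems whose energy satisfies the Legendre--Hadamard condition
(Theorem~\ref{hamthm}).

The argument is an induction on the period. Near any given point, a solution of period $2L$ is close
to a suitable solution of period $L$. Hence a uniform bound for \emph{all} solutions of period $L$
passes to period $2L$ with a small error, and for \eqref{sm} these errors are summable precisely
when $s>d+1$. The comparison of solutions with growing periods by a localized $L^2$-estimate goes
back to Bourgain \cite{Bo}, who obtained the necessary uniform bounds from an invariant Gibbs
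measure. Here they are produced by the induction itself. We combine it with the regularization
scheme of Bona and Smith \cite{BSm}.

Section 2 fixes the notation and explains how a map is made periodic and smooth without leaving its
target. The abstract theorem is proved in Section 3. In Section 4 we verify its hypotheses for
Schr\"odinger maps and prove Theorem~\ref{main}. Section 5 treats Hamiltonian systems and the
Euler--Korteweg equations.

\section{Function Spaces and Periodic Approximation}

\subsection{General notation}

We write $Q(y,L)$ for the cube with center $y$ and side $L$, and $\T_L=\rd/L\Z^d$. Periods $L$ are
positive integers. The pointwise quantity $\sum_{|\alpha|\le k}|\partial^\alpha f|$ is denoted by
$|f|_k$, and repeated spatial indices are summed. The constants in $\lesssim$ and $\asymp$ never
depend on a period or on the position of a cube.

For an integer $n\ge0$ and $0<\theta<1$ we use the norms
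\begin{gather*}
\nm{f}{C^n}=\max_{|\alpha|\le n}\nm{\partial^\alpha f}{L^\infty},\qquad
\nm{f}{H^n_{\ul}}=\sup_y\nm{f}{H^n(Q(y,1))},\\
\nm{f}{C^{n+\theta}}=\nm{f}{C^n}+\max_{|\alpha|=n}\ \sup_{0<|x-x'|\le1}
\frac{|\partial^\alpha f(x)-\partial^\alpha f(x')|}{|x-x'|^\theta}.
\end{gather*}

\subsection{Interpolation inequalities}

On a unit cube $q$ we have, for integers $0\le a<b$, the standard inequalities
\begin{align}
\nm{f}{H^n(q)}&\lesssim\nm{f}{H^a(q)}^{1-\theta}\nm{f}{H^b(q)}^{\theta},
&& n=(1-\theta)a+\theta b,\quad 0\le\theta\le1,\label{i1}\\
\nm{f}{C^n(q)}&\lesssim\nm{f}{H^a(q)}^{1-\theta}\nm{f}{H^b(q)}^{\theta},
&& n+\tfrac d2=(1-\theta)a+\theta b,\quad 0<\theta<1,\label{i2}\\
\nm{f}{C^n(q)}&\lesssim\nm{f}{L^\infty(q)}^{1-n/s}\nm{f}{C^s}^{n/s},&& 0\le n\le s.\label{i3}
\end{align}
Summation over cubes gives \eqref{i1} on $\T_L$.

If $X$ is a section of a Euclidean vector bundle over $\T_L$ with a metric connection $D$, then
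$$\nm{D^iX}{L^{2k/i}}\le C(d,k)\,\nm{X}{L^\infty}^{1-i/k}\,\nm{D^kX}{L^2}^{i/k},\qquad 0<i\le k.$$
This is the Gagliardo--Nirenberg inequality in the form given by Hamilton \cite[Section~12]{Ha}. His
proof uses only integration by parts and H\"older's inequality, so it applies to any metric
connection. It follows that for $k=k_1+\dots+k_l$,
\begin{equation}\label{prod}
\big\|\,|D^{k_1}X|\cdots|D^{k_l}X|\,\big\|_{L^2(\T_L)}\lesssim
\nm{X}{L^\infty}^{l-1}\,\nm{D^kX}{L^2(\T_L)} .
\end{equation}

\subsection{Folding and smoothing}

In this subsection and in Section 3, $M$ is either $\R^N$ or a compact submanifold of $\R^N$ without
boundary. A map into $M$ cannot in general be cut off, so we make it periodic by folding its domain.
Fix a smooth $1$-periodic function $\beta$ with $|\beta'|\le1$ and $\beta(t)=t$ for $|t|\le1/8$, and
define $\pi_{L,y}:\rd\to\rd$ by
$$\pi_{L,y}(x)_i=y_i+L\,\beta\big((x_i-y_i)/L\big).$$

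\begin{lemma}\label{fold}
Let $s>0$ and $f\in C^s(\rd,M)$. Then $f\circ\pi_{L,y}$ is $L$-periodic, takes values in $M$, agrees
with $f$ on $Q(y,L/4)$, and satisfies
$$\nm{f\circ\pi_{L,y}}{C^s}\le(1+c_1/L)\,\nm{f}{C^s},\qquad c_1=c_1(d,s).$$
\end{lemma}

\begin{proof}
Only the estimate needs a proof. With $\pi=\pi_{L,y}$, the chain rule gives
$$\partial^\alpha(f\circ\pi)=b_\alpha\,(\partial^\alpha f)\circ\pi
+\sum_{|\gamma|<|\alpha|}b_{\alpha\gamma}\,(\partial^\gamma f)\circ\pi .$$
Here $b_\alpha$ is a product of values of $\beta'$, so $|b_\alpha|\le1$. Each term of
$\nabla b_\alpha$, $b_{\alpha\gamma}$ and $\nabla b_{\alpha\gamma}$ contains a derivative of $\pi$
of order at least two, so these functions are $O(1/L)$. Since $\pi$ is $1$-Lipschitz, composition
with $\pi$ increases neither suprema nor H\"older seminorms, and the estimate follows.
\end{proof}

Next fix a real Schwartz function $\eta$ whose Fourier transform equals $1$ near the origin, and put
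$\eta_\lambda=\lambda^d\eta(\lambda\,\cdot)$. Let $\Pi:\R^N\to\R^N$ be a smooth map that fixes $M$
pointwise and sends a neighborhood of $M$ into $M$. The smoothing operator
$$S_\lambda f=\Pi\circ(\eta_\lambda*f),\qquad\lambda\ge1,$$
preserves periods. If $f$ takes values in $M$ and $\nm{f}{C^s}\le R$, then for integers $n<s<k$,
\begin{equation}\label{smooth}
\nm{S_\lambda f-f}{C^n}\le C_R\,\lambda^{n-s},\qquad
\nm{S_\lambda f}{C^k}\le C_{R,k}\,\lambda^{k-s}.
\end{equation}
Indeed, both bounds are classical for $g=\eta_\lambda*f$. The first passes to $\Pi\circ g$ because
$f=\Pi\circ f$. The second does because
$\nm{\Pi\circ g}{C^k}\lesssim1+\nm{g}{C^k}$, by the chain rule and \eqref{i3}. Moreover
$S_\lambda f$ takes values in $M$ as soon as $\lambda$ is large in terms of $R$.

\section{An Abstract Existence Theorem for Non-Decaying Data}

We consider an equation for maps into $M$ of the form
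\begin{equation}\label{eq}
\partial_tu=\sum_\alpha\partial^\alpha\big[F_\alpha(u,\nabla u,\dots,\nabla^ru)\big],
\end{equation}
where the sum is finite and the $F_\alpha$ are smooth. A \emph{solution} on $[0,T]$ is a map into
$M$ whose spatial derivatives of order at most $r$ are continuous and bounded on $[0,T]\times\rd$,
and which satisfies \eqref{eq} in the sense of distributions. Its \emph{size} is
$\sup_t\nm{u(t)}{C^r}$. We always assume $T\le1$.

\begin{deft}
Let $m\ge2$ and $r\ge\sigma\ge0$ be integers. Equation \eqref{eq} is of \emph{type}
$(m,r,\sigma)$ if the following conditions hold.

(H1) Every smooth periodic datum has a smooth solution with the same period on an interval
$[0,T^*)$. If $T^*<\infty$, then $\nm{u(t)}{C^r}$ is unbounded on this interval.

(H2) For infinitely many integers $k$, smooth $L$-periodic solutions of size at most $K$ satisfy
$$\nm{u(t)}{H^k(\T_L)}\le C_{K,k}\big(\nm{u(0)}{H^k(\T_L)}+L^{d/2}\big).$$

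(H3) If $u,v$ are solutions of size at most $K$ that are bounded in $H^{\sigma+m-1}_{\ul}$, then
$w=u-v$ satisfies, for all real $\phi\in C_c^\infty(\rd)$,
$$\nm{\phi w(t)}{H^\sigma}\le C_K\nm{\phi w(0)}{H^\sigma}
+C_K\int_0^t\big\|\,|\nabla\phi|_{\sigma+m-1}\,|w|_{\sigma+m-1}\big\|_{L^2}\,dt' .$$
\end{deft}

The last term in (H3) has the size of the commutator of $\phi$ with a differential operator of order
$m$. All three conditions are the usual output of the energy method. What matters is that the
constants depend on the solutions only through supremum norms.

\begin{thm}\label{abstract}
Assume that \eqref{eq} is of type $(m,r,\sigma)$ and that
$$\delta=s-r-md/2>0 .$$
For every $R$ there is a $T>0$ such that each $u_0\in C^s(\rd,M)$ of norm at most $R$ has a solution
$u$ on $[0,T]$, and these solutions have the following properties.

(a) $u(t)$ is bounded in $H^n_{\ul}$ for all integers $n<s-(m-1)d/2$. It is bounded in
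$C^{s-md/2}$ if $s-md/2\notin\Z$.

(b) If $u_0\in C^{s'}$ with $s'>s$, then (a) holds for $s'$ on the same interval.

(c) If $L\ge1$ and two such data satisfy $|u_0-v_0|\le L^{-s/(m-1)}$ on $Q(y,L)$, then
$$\nm{u(t)-v(t)}{C^r(Q(y,1))}\le C_R\,L^{-\delta/(m-1)}.$$

Furthermore, any datum has at most one solution that is bounded in $H^\kappa_{\ul}$, where
$\kappa=\sigma+(m-1)(\lfloor d/2\rfloor+1)$.
\end{thm}

\begin{rem}
For even $m$ the equation $\partial_tu=i\Delta^{m/2}u$ is of type $(m,0,0)$. For it the loss of
$md/2$ derivatives is optimal \cite{Mi}, so the H\"older exponent in (a) cannot be improved.
\end{rem}

\subsection{A substitute for finite speed of propagation}

The first lemma trades $m-1$ derivatives for each power of the distance.

\begin{lemma}\label{speed}
Let $\nu\ge1$ be an integer and $k=\sigma+\nu(m-1)$. Let $u,v$ be solutions of size at most $K$ that
are bounded in $H^k_{\ul}$. Then $w=u-v$ satisfies, for all $y$ and all $L\ge4$,
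$$\nm{w(t)}{H^\sigma(Q(y,1))}\le C\nm{w(0)}{H^\sigma(Q(y,L))}
+CL^{-\nu}\sup_{t'\le t}\nm{w(t')}{H^k(Q(y,L))},$$
where $C$ depends only on $K$, $\nu$ and the equation.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(Q(0,1/2))$ with $0\le\chi\le1$ and $\chi=1$ on $Q(0,1/4)$. We apply (H3)
with
$$\phi=\rho^\nu,\qquad\rho(x)=L\,\chi\big((x-y)/L\big).$$
The derivatives of $\rho$ of positive order are bounded independently of $L$. Hence
$|\nabla\phi|_{\sigma+m-1}\lesssim(1+\rho)^{\nu-1}$, and the oscillation of $\rho$ on unit cubes is
at most some constant $c_0\ge1$.

Tile $\rd$ by unit cubes $q$. Those that meet the support of $\phi$ lie in $Q(y,L)$. For such a cube
let $\rho_q=\sup_q\rho$ and
$$I_q=(1+\rho_q)^{\nu-1}\nm{w}{H^{\sigma+m-1}(q)} .$$
If $\rho_q\le2c_0$, then $I_q\lesssim\nm{w}{H^k(q)}$. If $\rho_q>2c_0$, then $\rho\ge\rho_q/2$ on
$q$, so $\rho_q^\nu/\phi$ is bounded on $q$ together with its derivatives. In this case \eqref{i1}
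gives
$$I_q\lesssim\big(\rho_q^\nu\nm{w}{H^\sigma(q)}\big)^{1-1/\nu}\nm{w}{H^k(q)}^{1/\nu}
\lesssim\nm{\phi w}{H^\sigma(q)}+\nm{w}{H^k(q)} .$$
Summing the squares, we bound the integrand in (H3) by a multiple of
$\nm{\phi w}{H^\sigma}+\nm{w}{H^k(Q(y,L))}$. Gronwall's inequality yields
$$\nm{\phi w(t)}{H^\sigma}\lesssim L^\nu\nm{w(0)}{H^\sigma(Q(y,L))}
+\sup_{t'\le t}\nm{w(t')}{H^k(Q(y,L))}.$$
Since $\phi=L^\nu$ on $Q(y,1)$, the lemma follows.
\end{proof}

This proves the uniqueness statement in Theorem~\ref{abstract}. Indeed, for $w(0)=0$ and
$\nu=\lfloor d/2\rfloor+1$, the right side in Lemma~\ref{speed} is $O(L^{d/2-\nu})$, which tends to
zero as $L\to\infty$.

\subsection{Comparison of consecutive periods}

Waves of frequency $\lambda$ travel with speed $\lambda^{m-1}$. We therefore tie the period to the
frequency of the smoothing by setting
$$L_j=2^j,\qquad\lambda_j=L_j^{1/(m-1)} .$$
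If $f$ is $L_j$-periodic and $S_{\lambda_j}f$ takes values in $M$, we write $U_jf$ for the smooth
periodic solution with datum $S_{\lambda_j}f$.

\begin{lemma}\label{compare}
Let $s>\sigma$, $j\ge5$ and $i\in\{j,j+1\}$. Let $f$ and $g$ be maps into $M$ with periods $L_i$ and
$L_j$ and with $C^s$-norms at most $R'$. Assume that $U_if$ and $U_jg$ exist on $[0,T]$ and have size
at most $K$, and that
$$|f-g|\le\lambda_j^{-s}\quad\text{on }Q(y,L_j/8).$$
Then $w=U_if-U_jg$ satisfies, for every integer $n\ge\sigma$ and $0\le t\le T$,
\begin{equation}\label{comp}
\nm{w(t)}{H^n(Q(y,1))}\le C\lambda_j^{\,n+(m-1)d/2-s},\qquad
\nm{w(t)}{C^n(Q(y,1))}\le C\lambda_j^{\,n+md/2-s}.
\end{equation}
The constant depends on $n,s,K,R'$ and the equation, but not on $j$, $y$ or $T$.
\end{lemma}

\begin{proof}
Write $L=L_j$ and $\lambda=\lambda_j$. By (H2) and \eqref{smooth}, the $H^k$-norms of both solutions
over a period are $O(L^{d/2}\lambda^{k-s})$ for infinitely many $k>s$. By \eqref{i1} this holds for
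all large $k$. Thus
\begin{equation}\label{high}
\nm{w(t)}{H^k(Q(y,L/8))}\lesssim L^{d/2}\lambda^{k-s}.
\end{equation}
On $Q(y,L/8)$ we have $|f-g|_\sigma\lesssim\lambda^{\sigma-s}$ by \eqref{i3}. Together with
\eqref{smooth} this gives
$$\nm{w(0)}{H^\sigma(Q(y,L/8))}\lesssim L^{d/2}\lambda^{\sigma-s}.$$
We apply Lemma~\ref{speed} on this cube, with $\nu$ so large that $k=\sigma+\nu(m-1)$ satisfies
\eqref{high} and $k>n+d/2$. Since $L^{-\nu}\lambda^{k}=\lambda^\sigma$, we obtain
$$\nm{w(t)}{H^\sigma(Q(y,1))}\lesssim L^{d/2}\lambda^{\sigma-s}.$$
Now interpolate with \eqref{high} by \eqref{i1} and \eqref{i2}, and use
$L^{d/2}=\lambda^{(m-1)d/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}

\begin{proof}
Let $c_1$ be the constant of Lemma~\ref{fold}, and set
$$R_j=R\prod_{i\ge j}(1+c_1/L_i),\qquad R'=R_0<\infty,\qquad K=R'+4 .$$
Let $\cD_j$ be the set of all $L_j$-periodic maps into $M$ with $C^s$-norm at most $R_j$.
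Lemma~\ref{fold} shows that
\begin{equation}\label{down}
f\in\cD_{j+1}\quad\Longrightarrow\quad f\circ\pi_{L_j,y}\in\cD_j\quad\text{for every }y .
\end{equation}
Let $C_*$ be the constant in \eqref{comp} for $n=r$ and these values of $K$ and $R'$. Choose
$j_0\ge5$ so large that
$$\sum_{j\ge j_0}C_*\lambda_j^{-\delta}\le1,$$
and so that for $j\ge j_0$ and $f\in\cD_j$ the map $S_{\lambda_j}f$ takes values in $M$ and has
$C^r$-norm at most $R'+1$.

\emph{Step 1: A time that is independent of the period.} We claim that there is a $T>0$ such that,
for all $j\ge j_0$ and $f\in\cD_j$, the solution $U_jf$ exists on $[0,T]$ and has size at most
$$K_j=R'+2+\sum_{j_0\le i<j}C_*\lambda_i^{-\delta}\le K-1 .$$

For $j=j_0$ the data form a bounded set in every $H^k(\T_{L_{j_0}})$. As long as $t\le1$ and the size
is at most $K$, condition (H2) and the Sobolev embedding bound all spatial derivatives of the
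solution. By \eqref{eq} we then have $\nm{\partial_tU_{j_0}f}{C^r}\le C_0$, with $C_0\ge1$
independent of $f$. Put $T=1/C_0$. On any subinterval $[0,t]$ of $[0,T]$, the bound $K$ for the size
thus improves to $R'+2$. By continuity and (H1), the claim holds for $j_0$.

Suppose that it holds for some $j\ge j_0$, and let $f\in\cD_{j+1}$. Let $[0,t]\subset[0,T]$ be an
interval on which $U_{j+1}f$ exists and has size at most $K$. Given $y\in\rd$, put
$g=f\circ\pi_{L_j,y}$. By \eqref{down} and the induction hypothesis, $U_jg$ has size at most $K_j$.
Since $g=f$ on $Q(y,L_j/4)$, Lemma~\ref{compare} gives
$$\nm{U_{j+1}f}{C^r(Q(y,1))}\le K_j+C_*\lambda_j^{-\delta}=K_{j+1}\quad\text{on }[0,t].$$
As $y$ is arbitrary, the bound $K$ for the size improves to $K_{j+1}<K$. Continuity and (H1) again
give existence on all of $[0,T]$, and the claim is proved.

\emph{Step 2: Passage to the limit.} Let $\nm{u_0}{C^s}\le R$. Then
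$u_0\circ\pi_{L_j,y}\in\cD_j$, so the solutions
$$u_{j,y}=U_j(u_0\circ\pi_{L_j,y}),\qquad j\ge j_0,$$
exist on $[0,T]$ and have size at most $K$. The differences $w_{j,y}=u_{j+1,y}-u_{j,y}$ satisfy
\eqref{comp}. In particular $u_{j,y}$ converges in $C^r(Q(y,1))$, uniformly in $t$.

For fixed $y$ and large $j$ we have $Q(y,L_j/8)\subset Q(0,L_j/4)$, so Lemma~\ref{compare} shows that
$u_{j,0}-u_{j,y}\to0$ in the same sense. Hence $u_{j,0}$ converges locally uniformly, with its
spatial derivatives up to order $r$, to a map $u$. This map is a solution of size at most $K$, and
$u(0)=u_0$ by \eqref{smooth}. Moreover,
\begin{equation}\label{series}
u=u_{j,y}+\sum_{i\ge j}w_{i,y}\quad\text{on }[0,T]\times Q(y,1),\qquad j\ge j_0 .
\end{equation}

\emph{Step 3: Properties of the solution.} All spatial derivatives of $u_{j_0,y}$ are bounded
uniformly in $y$. So the $H^n_{\ul}$-bounds in (a) follow by summing \eqref{comp} in \eqref{series}.
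If $s-md/2=n+\theta$ with $n\in\Z$ and $0<\theta<1$, then $n\ge r$. For $|\alpha|=n$ and
$x,x'\in Q(y,1)$ we get
$$\sum_i|\partial^\alpha w_{i,y}(t,x)-\partial^\alpha w_{i,y}(t,x')|
\lesssim\sum_i\min\big(\lambda_i^{-\theta},\,|x-x'|\lambda_i^{1-\theta}\big)
\lesssim|x-x'|^\theta .$$
This proves (a). If $u_0\in C^{s'}$, then the maps $u_0\circ\pi_{L_j,y}$ are bounded in $C^{s'}$.
Lemma~\ref{compare} applies to the same solutions $u_{j,y}$ with $s'$ in place of $s$, and (b)
follows.

In (c) we may assume that $L\ge L_{j_0}$. Choose $j$ with $L_j\le L<L_{j+1}$. By
Lemma~\ref{compare} and \eqref{series}, each of $u_{j,y}-v_{j,y}$, $u-u_{j,y}$ and $v-v_{j,y}$ is
$O(\lambda_j^{-\delta})$ in $C^r(Q(y,1))$. This proves (c).
\end{proof}

\section{Schr\"odinger Maps with Bounded Data}

Let $\tilde J(p)$ be the orthogonal projection onto $T_pM$ followed by $J(p)$, and extend $\tilde J$
smoothly to $\R^N$. Then \eqref{sm} becomes
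$$\partial_tu=\partial_j\big(\tilde J(u)\partial_ju\big)-\partial_j\big(\tilde J(u)\big)\partial_ju .$$
This has the form \eqref{eq} with $r=1$, and it is the meaning we give to weak solutions. We will
show that the equation is of type $(2,1,0)$. The computations are close to those in
\cite{DW,McG,SW}. We include them because we need their exact dependence on the solution and on the
period.

\subsection{Periodic Solutions}

\begin{lemma}\label{smenergy}
Equation \eqref{sm} satisfies (H1) and (H2) with $r=1$.
\end{lemma}

\begin{proof}
Let $u$ be a smooth $L$-periodic solution of size at most $K$. Let $D$ be the pull-back of the
Levi-Civita connection and $X=(\partial_1u,\dots,\partial_du)$. We apply $D^{k+1}$ to
$\partial_tu=JD_j\partial_ju$ and commute derivatives. The complex structure is parallel, and the
commutators $[D_i,D_j]$ and $[D_t,D_i]$ are the curvature of $M$ evaluated on
$(\partial_iu,\partial_ju)$ and on $(JD_j\partial_ju,\partial_iu)$. Therefore
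$$D_tD^kX=JD_jD_jD^kX+G_k,\qquad|G_k|\lesssim\sum|D^{k_1}X|\cdots|D^{k_l}X|,$$
where the sum runs over $l\ge3$ and $k_1+\dots+k_l=k+3-l\le k$. Since $J$ is skew,
$$\int_{\T_L}\langle JD_jD_jY,Y\rangle=-\int_{\T_L}\langle JD_jY,D_jY\rangle=0$$
for every section $Y$. By \eqref{prod}, the energy $E_k=\sum_{i\le k}\nm{D^iX}{L^2}^2$ thus satisfies
$E_k'\le C_{K,k}E_k$.

The difference $\nabla^kX-D^kX$ is a sum of products of derivatives of $X$ of total order less than
$k$, with coefficients that are smooth functions of $u$. These products can be written with either
covariant or ordinary derivatives. Applying \eqref{prod} for both connections, we find
$E_k\asymp\nm{\nabla u}{H^k(\T_L)}^2$, with constants that depend only on $K$, $k$, $d$ and $M$. This
proves (H2).

Ding and Wang \cite{DW} proved that a smooth map from a closed Riemannian manifold into $M$ has a
smooth Schr\"odinger flow, for a time that is bounded below in terms of a fixed Sobolev norm of the
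map. Together with (H2) this gives (H1).
\end{proof}

\subsection{The Distance between Two Solutions}

For the proof of Theorem~\ref{main}(b) we allow an error in one of the two equations.

\begin{lemma}\label{smdiff}
Let $u,v$ be maps into $M$ of size at most $K$. Assume that $u$ solves \eqref{sm} and that
$\partial_tv=J\tau(v)+g$ with $g$ bounded. Then $w=u-v$ satisfies, for real $\phi\in C_c^\infty$,
$$\nm{\phi w(t)}{L^2}\le C_K\nm{\phi w(0)}{L^2}
+C_K\int_0^t\Big(\big\|\,|\nabla\phi|\,|w|_1\big\|_{L^2}+\nm{\phi g}{L^2}\Big)\,dt' .$$
In particular, (H3) holds with $m=2$ and $\sigma=0$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a smooth function on $M\times M$ that equals half the squared Riemannian distance near
the diagonal and is positive off the diagonal. Then $\Phi(p,q)\asymp|p-q|^2$. For
$Z=(X,Y)\in T_pM\times T_qM$ put $JZ=(JX,JY)$. We claim that
\begin{equation}\label{hess}
\begin{split}
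|d\Phi(JZ)|&\lesssim|p-q|\,\big(|X-Y|+|p-q|\,|Z|\big),\\
|\Hess\Phi(Z,JZ)|&\lesssim|p-q|^2|Z|^2 .
\end{split}
\end{equation}

By compactness it suffices to consider points at a small distance $\ell$. Let $\gamma:[0,1]\to M$ be
the minimal geodesic from $p$ to $q$, let $P$ be parallel transport along it, and let $V$ be the
Jacobi field with $V(0)=X$ and $V(1)=Y$. The formulas for the first and second variation read
\begin{align*}
d\Phi(Z)&=\langle\dot\gamma(1),Y-PX\rangle,\\
\Hess\Phi(Z,Z)&=\int_0^1\Big(|V'|^2-\langle\mathrm{Rm}(V,\dot\gamma)\dot\gamma,V\rangle\Big).
\end{align*}
In a parallel frame $|V''|\lesssim\ell^2|V|$. For small $\ell$ it follows that $|V|\lesssim|Z|$ and
$V'=Y-PX+O(\ell^2|Z|)$. Hence
$$\Hess\Phi(Z,Z)=|Y-PX|^2+O(\ell^2|Z|^2).$$
Because $M$ is K\"ahler, $P$ commutes with $J$. By polarization, the main term of $\Hess\Phi(Z,JZ)$
is therefore $\langle Y-PX,J(Y-PX)\rangle=0$. As $|PX-X|\lesssim\ell|X|$ in $\R^N$, both bounds in
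\eqref{hess} follow.

Now let $U=(u,v)$ and $e(t)=\int\phi^2\,\Phi(U)\,dx$. One integration by parts gives
$$e'=-\int\phi^2\Hess\Phi(\partial_jU,J\partial_jU)
-2\int\phi\,\partial_j\phi\;d\Phi(J\partial_jU)+\int\phi^2\,d\Phi(0,g).$$
The chain rule used here is justified by extending $\Phi$ smoothly to $\R^{2N}$ and mollifying in
$x$, since $U$ is bounded in $C^1$ and $\partial_tU\in L^\infty H^{-1}_{\mathrm{loc}}$. By
\eqref{hess} and $|d\Phi|\lesssim|p-q|$,
$$e'\le C_Ke+C_Ke^{1/2}\Big(\big\|\,|\nabla\phi|\,|w|_1\big\|_{L^2}+\nm{\phi g}{L^2}\Big),$$
and Gronwall's inequality finishes the proof.
\end{proof}

Let $\kappa=\lfloor d/2\rfloor+1$. We repeat the proof of Lemma~\ref{speed} with $\nu=\kappa$ and
carry along the term $\nm{\phi g}{L^2}\le L^\kappa\nm{g}{L^2}$. If $L\ge4$ and $w(0)=0$ on $Q(0,L)$,
the result is
\begin{equation}\label{forced}
\nm{w(t)}{L^2(Q(0,1))}\le C_K\Big(\int_0^t\nm{g}{L^2}\,dt'
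+L^{d/2-\kappa}\sup_{t'\le t}\nm{w(t')}{H^\kappa_{\ul}}\Big).
\end{equation}

\subsection{Proof of Theorem \ref{main}(a) and Corollary \ref{local}}

\begin{proof}
By Lemmas \ref{smenergy} and \ref{smdiff}, Theorem~\ref{abstract} applies with
$(m,r,\sigma)=(2,1,0)$ and $\delta=s-d-1$. Since $\kappa\le d/2+1<s-d/2$, the solution is admissible,
and it is the only admissible one. This proves Theorem~\ref{main}(a).

Parts (a) and (c) of Corollary~\ref{local} follow from parts (c) and (b) of Theorem~\ref{abstract},
the time derivatives being controlled by the equation. By uniqueness, translated data give
translated solutions. So if $\sup|u_0(\cdot+h)-u_0|\le\varepsilon\le1$, then
Corollary~\ref{local}(a) with $L=\varepsilon^{-1/s}$ shows that
$\sup|u(t,\cdot+h)-u(t)|\lesssim\varepsilon^{\delta/s}$. This proves Corollary~\ref{local}(b).
\end{proof}

\subsection{Focusing Waves and the Proof of Theorem \ref{main}(b)}

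As in the theory of dispersive blow-up \cite{BSa}, we use waves that arrive from far away and focus
at a prescribed time. Their gradient is large for so short a time that the nonlinearity has no effect
on them. To reach the endpoint $s=d+1$ we use the divergence of $\int|\xi|^{-d}\,d\xi$.

\begin{proof}
Fix $p\in M$ and a unit vector $\mathbf e$ in the coordinate space. Let $\psi$ be the inverse of a
holomorphic normal chart at $p$. Thus $\psi(0)=p$, the differential $d\psi_0$ is isometric, and the
Christoffel symbols satisfy $|\Gamma(z)|\lesssim|z|$. In this chart \eqref{sm} reads
$$\partial_tz=i\Delta z+i\,\Gamma(z)(\partial_jz,\partial_jz).$$
Fix a small $\varepsilon>0$. For each integer $n\ge1$ we construct a wave that focuses at time $1/n$.

\emph{Step 1: The profile.} Write $\hat b(\xi)=\int b(x)e^{-ix\cdot\xi}dx$, and define a Schwartz
function $b_n$ by
$$\hat b_n(\xi)=\varepsilon\,n^{-d/2}\,\xi_1|\xi|^{-d-2}a_n(\xi),$$
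where $a_n\in C_c^\infty(\rd\setminus\{0\})$ and $0\le a_n\le1$. Since
$\int\xi_1^2|\xi|^{-d-2}\,d\xi=\infty$, we may choose $a_n$ so that $|\partial_1b_n(0)|>n$. The maps
$h:Q(0,1)\to\R^N$ with $\nm{\partial_1h}{L^\infty}\le n$ form a closed subset of $L^2(Q(0,1))$ that
does not contain $d\psi_0(b_n\mathbf e)$. Let $4\gamma_n>0$ be the distance between this map and that
set.

\emph{Step 2: The wave.} For large $\lambda$ and $0\le t\le1$, put
$$z_n(t,x)=\lambda^{-1}\big(e^{i\lambda^2(t-1/n)\Delta}b_n\big)(\lambda x)\,\mathbf e,\qquad
v_n=\psi(z_n).$$
Then $\partial_tz_n=i\Delta z_n$, and by the dispersive estimate
\begin{gather*}
\nm{z_n}{L^\infty}\le C_n\lambda^{-1},\qquad\nm{z_n(t)}{L^2}\le C_n\lambda^{-1-d/2},\\
\nm{\nabla z_n(t)}{L^\infty}\le C_n\big(1+\lambda^2|t-1/n|\big)^{-d/2}.
\end{gather*}
So $v_n$ is well defined, and its size is at most some $K_n\ge n$ that is independent of $\lambda$.
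The error $g_n=\partial_tv_n-J\tau(v_n)$ satisfies $|g_n|\lesssim|z_n||\nabla z_n|^2$. Hence
$$\lambda^{1+d/2}\int_0^1\nm{g_n}{L^2}\,dt\longrightarrow0\qquad(\lambda\to\infty).$$
The explicit kernel of $e^{it\Delta}$ shows that
$|4\pi t|^{d/2}\nm{e^{it\Delta}b}{L^\infty}\to\nm{\hat b}{L^\infty}$ as $|t|\to\infty$, for every
Schwartz function $b$. Therefore
$$\nm{\partial^\alpha z_n(0)}{L^\infty}=\lambda^{|\alpha|-d-1}\Big(\frac n{4\pi}\Big)^{d/2}
\big(\nm{\xi^\alpha\hat b_n}{L^\infty}+o(1)\big).$$
For $|\alpha|=d+1$ we have $\nm{\xi^\alpha\hat b_n}{L^\infty}\le\varepsilon n^{-d/2}$. So
$\nm{z_n(0)}{C^{d+1}}\le\varepsilon$ for large $\lambda$.

Let $B_n$ be the constant in \eqref{forced} for $K=K_n$. We fix $\lambda=\mu_n\ge1$ so large that the
last bound holds and
\begin{equation}\label{choice}
\begin{gathered}
B_n\,\mu_n^{1+d/2}\int_0^1\nm{g_n}{L^2}\,dt\le\gamma_n,\\
\big\|\mu_n\big(\psi(\mu_n^{-1}b_n\mathbf e)-p\big)-d\psi_0(b_n\mathbf e)\big\|_{L^2(Q(0,1))}
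\le\gamma_n .
\end{gathered}
\end{equation}
Since $\kappa>d/2$, we can then choose $\ell_n\ge4$ with
\begin{equation}\label{far}
B_n\,\mu_n^{1+d/2}\,\ell_n^{\,d/2-\kappa}\Big(n+\sup_t\nm{v_n(t)}{H^\kappa_{\ul}}\Big)\le\gamma_n .
\end{equation}

\emph{Step 3: The datum.} Take $\zeta\in C_c^\infty(\rd)$ equal to $1$ on $Q(0,1)$, and set
$$u_0(x)=\psi\Big(\sum_n\zeta\big((x-y_n)/\ell_n\big)\,z_n(0,x-y_n)\Big),$$
where the points $y_n$ are chosen so that the supports of the summands are at mutual distance at
least $1$. Then $\nm{u_0-p}{C^{d+1}}\lesssim\varepsilon$.

Suppose that $u$ is an admissible solution on $[0,T]$ with this datum. Choose $n\ge1/T$ larger than
the size of $u$ and than $\sup_t\nm{u(t)}{H^\kappa_{\ul}}$. We apply \eqref{forced} to
$u(t,y_n+\cdot)$ and $v_n$ at time $1/n$, and rescale. By \eqref{choice} and \eqref{far}, the map
$$h(x)=\mu_n\big(u(1/n,\,y_n+x/\mu_n)-p\big)$$
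is within $3\gamma_n$ of $d\psi_0(b_n\mathbf e)$ in $L^2(Q(0,1))$. But
$\nm{\partial_1h}{L^\infty}\le n$, which contradicts the definition of $\gamma_n$.
\end{proof}

\section{Applications to Other Cauchy Problems}

\subsection{Hamiltonian Schr\"odinger systems}

Let $J$ now be a constant, invertible, skew-symmetric $N\times N$ matrix, and let
$F(u,p_1,\dots,p_d)$ be a smooth real function on $(\R^N)^{d+1}$. The Hamiltonian flow of the energy
$\int F(u,\nabla u)\,dx$ is
\begin{equation}\label{ham}
\partial_tu=J\,\cE(u),\qquad
\cE(u)=-\partial_j\big[F_{p_j}(u,\nabla u)\big]+F_u(u,\nabla u).
\end{equation}
We assume the Legendre--Hadamard condition, namely that the symmetric matrix
$$A(\xi)=F_{p_jp_k}(u,p)\,\xi_j\xi_k$$
is positive definite for all $(u,p)$ and all $\xi\ne0$. When $N=2$, \eqref{ham} is a scalar
quasilinear Schr\"odinger equation of the kind studied on tori in \cite{FI}. The following result
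needs no smallness, no non-trapping condition, and no assumption on the multiplicities of the
characteristics.

\begin{thm}\label{hamthm}
Equation \eqref{ham} is of type $(2,3,1)$. Consequently, for $s>d+3$ every $u_0\in C^s(\rd,\R^N)$
has a unique local solution that is bounded in $C^3\cap H^{\lfloor d/2\rfloor+2}_{\ul}$, and all
conclusions of Theorem~\ref{abstract} hold.
\end{thm}

\begin{proof}
We treat at the same time the equations with $J_\varepsilon=J-\varepsilon I$ in place of $J$, where
$0\le\varepsilon\le1$. All constants are independent of $\varepsilon$. For a solution of size at most
$K$, the equation bounds $\partial_tu$ and $\partial_t\nabla u$ in terms of $K$.

\emph{Step 1: A linear estimate.} Let $\cL=\cE'(u)$ be the linearization. It is the operator of the
symmetric form
$$B(V,W)=\int F''(u,\nabla u)\big[(V,\nabla V),(W,\nabla W)\big]\,dx,$$
whose coefficients are bounded together with their first derivatives in $x$ and $t$. By G\aa rding's
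inequality there is a $C_1$ such that
$$e(V)=B(V,V)+C_1\nm{V}{L^2}^2\asymp\nm{V}{H^1}^2$$
on $\rd$ and on every $\T_L$. Suppose that $\partial_tV=J_\varepsilon(\cL V+G)$. Since
$\langle\cL V,J_\varepsilon\cL V\rangle\le0$,
\begin{align*}
\frac d{dt}e(V)&\le(\partial_tB)(V,V)+2B(V,J_\varepsilon G)+2C_1B(V,J_\varepsilon^{\mathsf T}V)
+2C_1\langle V,J_\varepsilon G\rangle\\
&\lesssim\nm{V}{H^1}^2+\nm{V}{H^1}\nm{G}{H^1}.
\end{align*}
Therefore
\begin{equation}\label{lin}
\nm{V(t)}{H^1}\lesssim\nm{V(0)}{H^1}+\int_0^t\nm{G}{H^1}\,dt' .
\end{equation}

\emph{Step 2: Condition (H3).} The difference $w=u-v$ of two solutions satisfies
$\partial_tw=J\bar\cL w$, where $\bar\cL=\int_0^1\cE'(v+\theta w)\,d\theta$ has all the properties
used in Step 1. We apply \eqref{lin} to $V=\phi w$ and $G=[\phi,\bar\cL]w$. Since
$|G|_1\lesssim|\nabla\phi|_2\,|w|_2$, this gives (H3).

\emph{Step 3: Condition (H2).} Let $u$ be smooth, $L$-periodic and of size at most $K$. Consider
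expressions
$$c(u,\nabla u)\,\partial^{\alpha_1}u\cdots\partial^{\alpha_l}u,\qquad|\alpha_i|\ge2,$$
with $c$ smooth. We call $\max|\alpha_i|$ the \emph{order} of such an expression (it is $1$ if $l=0$)
and $\sum(|\alpha_i|-1)$ its \emph{weight}. A spatial derivative raises order and weight by at most
$1$. By the equation, a time derivative raises them by at most $2$.

If $k\ge3$, then an expression of order at most $k$ and weight at most $k+1$ has $L^2$-norm
\begin{equation}\label{weight}
\lesssim\nm{u}{H^k}+L^{d/2}.
\end{equation}
This is clear if at most one factor has order $3$ or more. If there are at least two such factors,
then their orders satisfy $\sum(|\alpha_i|-3)\le k-3$, and \eqref{prod} applies with $X=\nabla^3u$.

Let $n\ge2$ and $V_n=\partial_t^nu$. By induction $V_n=P_nu+Y_n$. Here $P_n$ is a differential
operator of order $2n$ with symbol $(J_\varepsilon A(\xi))^n$, and $Y_n$ is a sum of expressions of
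order and weight at most $2n-1$. The operator $P_n$ is uniformly elliptic with Lipschitz
coefficients. The interior elliptic estimate, summed over unit cubes, gives
$$\nm{u}{H^{2n+1}}\lesssim\nm{P_nu}{H^1}+\nm{u}{H^{2n}}.$$
By \eqref{weight} we have $\nm{Y_n}{H^1}\lesssim\nm{u}{H^{2n}}+L^{d/2}$. We absorb $\nm{u}{H^{2n}}$ by
means of \eqref{i1} and $\nm{u}{L^2}\le KL^{d/2}$, and obtain
\begin{equation}\label{equiv}
\nm{V_n}{H^1}+L^{d/2}\asymp\nm{u}{H^{2n+1}}+L^{d/2}.
\end{equation}

Next, $\partial_tV_n=J_\varepsilon(\cL V_n+G_n)$ with $G_n=\partial_t^n\cE(u)-\cL V_n$. Once the terms
linear in $(V_n,\nabla V_n)$ are removed, $\partial_t^n[F_{p_j}(u,\nabla u)]$ and
$\partial_t^n[F_u(u,\nabla u)]$ contain only $V_i$ and $\nabla V_i$ with $i<n$. So they have order at
most $2n-1$ and weight at most $2n$. Hence $G_n$ and $\nabla G_n$ have order at most $2n+1$ and weight
at most $2n+2$, and \eqref{weight} gives
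$$\nm{G_n}{H^1}\lesssim\nm{u}{H^{2n+1}}+L^{d/2}.$$
Now \eqref{lin}, \eqref{equiv} and Gronwall's inequality prove (H2) for $k=2n+1$.

\emph{Step 4: Condition (H1).} For $\varepsilon>0$ the matrix $J_\varepsilon A$ is similar to
$A^{1/2}JA^{1/2}-\varepsilon A$, so its eigenvalues have negative real parts. The system is thus
parabolic in the sense of Petrovskii. For smooth data on a torus such a system has a smooth local
solution, which can be continued as long as its Sobolev norms stay bounded
\cite[Ch.~15, Section~8]{Ta}.

Put $K=\nm{u_0}{C^3}+2$ and fix an odd $k>5+d/2$. While the size is at most $K$, Step 3 bounds
$\nm{u}{C^5}$ and hence $\nm{\partial_tu}{C^3}$. So the size stays below $K$ for a time that depends
only on $L$ and $\nm{u_0}{H^k}$. On this interval all Sobolev norms are bounded uniformly in
$\varepsilon$. Along a subsequence $\varepsilon\to0$ we obtain a smooth solution of \eqref{ham}. By
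(H2) it can be continued as long as its $C^3$-norm is bounded.

Finally $\lfloor d/2\rfloor+2<s-d/2$, so the solution given by Theorem~\ref{abstract} lies in the
uniqueness class.
\end{proof}

\subsection{The Euler--Korteweg System}

The irrotational motion of a capillary fluid with density $\varrho$ and velocity $\nabla\varphi$ is
governed by
\begin{equation}\label{ek}
\left\{\begin{aligned}
\partial_t\varrho+\operatorname{div}(\varrho\nabla\varphi)&=0,\\
\partial_t\varphi+\tfrac12|\nabla\varphi|^2+W'(\varrho)
&=a(\varrho)\Delta\varrho+\tfrac12a'(\varrho)|\nabla\varrho|^2,
\end{aligned}\right.
\end{equation}
where $W$ and $a>0$ are smooth on $(0,\infty)$. Sobolev perturbations of a given solution were
treated in \cite{BDD}, where vorticity is also allowed.

\begin{cor}
Let $s>d+3$. If $\varrho_0\in C^s$, $\inf\varrho_0>0$ and $\nabla\varphi_0\in C^{s-1}$, then
\eqref{ek} has a classical solution on an interval $[0,T]$, with $\varrho$ and $1/\varrho$ bounded in
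$C^3$ and $\nabla\varphi$ bounded in $C^2$.
\end{cor}

\begin{proof}
The system is Hamiltonian in the canonical variables $(\varrho,\varphi)$, with energy density
$$F=\tfrac12\varrho|\nabla\varphi|^2+\tfrac12a(\varrho)|\nabla\varrho|^2+W(\varrho).$$
The substitution $u=\sqrt{2\varrho}\,e^{i\varphi}$ preserves area. It therefore turns \eqref{ek} into
\eqref{ham} with $N=2$, and $u_0\in C^s$. In the new variables the gradient part of $F$ is
$\frac12g_u(\partial_ju,\partial_ju)$ for a Riemannian metric $g$ on $\R^2\setminus\{0\}$.

We modify $g$ and $W$ where $\varrho<\frac12\inf\varrho_0$, so that they extend to a smooth metric
and a smooth function on $\R^2$. Then Theorem~\ref{hamthm} applies. Since $\partial_tu$ is bounded,
the solution avoids the modified region for a positive time. Its phase lifts to a real function
$\varphi$, because $[0,T]\times\rd$ is simply connected.
\end{proof}

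\begin{rem}
In contrast to Theorem~\ref{main}, we do not claim that the condition $s>d+3$ in this section is
optimal.
\end{rem}

\begin{thebibliography}{20}

\bibitem{ABZ}
T.~Alazard, N.~Burq, and C.~Zuily,
\newblock Cauchy theory for the gravity water waves system with non-localized initial data,
\newblock Ann.\ Inst.\ H.~Poincar\'e Anal.\ Non Lin\'eaire {\bf 33} (2016), 337--395.

\bibitem{BO}
\'A.~B\'enyi and K.~A.~Okoudjou,
\newblock Local well-posedness of nonlinear dispersive equations on modulation spaces,
\newblock Bull.\ Lond.\ Math.\ Soc.\ {\bf 41} (2009), 549--558.

\bibitem{BDD}
S.~Benzoni-Gavage, R.~Danchin, and S.~Descombes,
\newblock On the well-posedness for the Euler--Korteweg model in several space dimensions,
\newblock Indiana Univ.\ Math.\ J.\ {\bf 56} (2007), 1499--1579.

\bibitem{BSa}
J.~L.~Bona and J.-C.~Saut,
\newblock Dispersive blow-up II. Schr\"odinger-type equations, optical and oceanic rogue waves,
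\newblock Chin.\ Ann.\ Math.\ Ser.\ B {\bf 31} (2010), 793--818.

\bibitem{BSm}
J.~L.~Bona and R.~Smith,
\newblock The initial-value problem for the Korteweg--de Vries equation,
\newblock Philos.\ Trans.\ Roy.\ Soc.\ London Ser.\ A {\bf 278} (1975), 555--601.

\bibitem{Bo}
J.~Bourgain,
\newblock Invariant measures for NLS in infinite volume,
\newblock Comm.\ Math.\ Phys.\ {\bf 210} (2000), 605--620.

\bibitem{DW}
W.~Ding and Y.~Wang,
\newblock Local Schr\"odinger flow into K\"ahler manifolds,
\newblock Sci.\ China Ser.\ A {\bf 44} (2001), 1446--1464.

\bibitem{FI}
R.~Feola and F.~Iandoli,
\newblock Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori,
\newblock J.\ Math.\ Pures Appl.\ {\bf 157} (2022), 243--281.

\bibitem{Ha}
R.~S.~Hamilton,
\newblock Three-manifolds with positive Ricci curvature,
\newblock J.\ Differential Geom.\ {\bf 17} (1982), 255--306.

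\bibitem{Ka}
T.~Kato,
\newblock The Cauchy problem for quasi-linear symmetric hyperbolic systems,
\newblock Arch.\ Rational Mech.\ Anal.\ {\bf 58} (1975), 181--205.

\bibitem{KPV}
C.~E.~Kenig, G.~Ponce, and L.~Vega,
\newblock The Cauchy problem for quasi-linear Schr\"odinger equations,
\newblock Invent.\ Math.\ {\bf 158} (2004), 343--388.

\bibitem{Kl}
F.~Klaus,
\newblock Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$,
\newblock arXiv:2609.29147 (2026).

\bibitem{KWXZ}
S.~Kotani, Y.~Wang, J.~Xu, and S.~Zhang,
\newblock Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions,
\newblock arXiv:2609.23324 (2026).

\bibitem{MMT}
J.~L.~Marzuola, J.~Metcalfe, and D.~Tataru,
\newblock Quasilinear Schr\"odinger equations III: large data and short time,
\newblock Arch.\ Ration.\ Mech.\ Anal.\ {\bf 242} (2021), 1119--1175.

\bibitem{McG}
H.~McGahagan,
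\newblock An approximation scheme for Schr\"odinger maps,
\newblock Comm.\ Partial Differential Equations {\bf 32} (2007), 375--400.

\bibitem{Mi}
A.~Miyachi,
\newblock On some singular Fourier multipliers,
\newblock J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.\ {\bf 28} (1981), 267--315.

\bibitem{SW}
C.~Song and Y.~Wang,
\newblock Uniqueness of Schr\"odinger flow on manifolds,
\newblock Comm.\ Anal.\ Geom.\ {\bf 26} (2018), 217--235.

\bibitem{SSB}
P.-L.~Sulem, C.~Sulem, and C.~Bardos,
\newblock On the continuous limit for a system of classical spins,
\newblock Comm.\ Math.\ Phys.\ {\bf 107} (1986), 431--454.

\bibitem{Ta}
M.~E.~Taylor,
\newblock ``Partial Differential Equations III: Nonlinear Equations'',
\newblock 2nd ed., Springer, New York, 2011.

\end{thebibliography}
\end{document}
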